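\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}

\begin{document}
\title[Relaxation of ASEP]{Rate of relaxation to equilibrium\\ in the asymmetric simple exclusion process on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

The asymmetric simple exclusion process on $\Z$ is known to converge locally to Bernoulli product measures. We determine the rate. For stationary, periodic, step and slowly varying initial data, the law of $\ell$ consecutive sites at time $t$ is within $O(\sqrt\ell\,t^{-1/3})$ of equilibrium in total variation, away from shocks. For typical equilibrium data this order is attained for all $\ell\le t^{2/3}$. In particular the variance of the semigroup applied to a generic local function is of exact order $t^{-2/3}$. The dependence on $\ell$ comes from the $q$-boson matrix product state of two classes of particles, as seen from a defect.

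\section{Introduction}\label{sec1}

The asymmetric simple exclusion process (ASEP) \cite{Sp} is the basic model of particles driven along a line. Each particle on $\Z$ jumps to the right at rate $1$ and to the left at rate $q<1$, provided the target site is empty. The Bernoulli product measures $\nu_\rho$ are stationary. It has long been known that, away from shocks, a wide class of initial states converges locally to one of them \cite{L75,AV,La,BM}. These theorems give no rate.

For reversible conservative dynamics the rate is understood. If $P_t$ is the semigroup and $f$ is a generic local function, the variance of $P_tf$ decays like $t^{-1/2}$ in one dimension; see \cite{BZ,JLQY}. With a drift, the scaling theory of \cite{vBKS} replaces the diffusive length $t^{1/2}$ by $t^{2/3}$. One therefore expects
\begin{align}\label{pred}
\Var_{\nu_\rho}(P_tf)\asymp t^{-2/3},
\end{align}
and that a window of $\ell$ sites forgets its initial state in a time of order $\ell^{3/2}$.

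The length $t^{2/3}$ was established by Bal\'azs and Sepp\"al\"ainen \cite{BS10,BS09}, and the scaling limit of the height function is known \cite{QS,ACH}. Neither result gives (\ref{pred}). The first concerns only the part of $P_tf$ that is linear in the initial data, and the second does not resolve individual sites. The closest results are for exponential last passage percolation, which corresponds to $q=0$. There Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS} proved that passage time increments agree with stationary ones on short windows, with a polynomial error. Busani and Ferrari \cite{BF} reached the exponent $1/2$ in the window size up to a logarithmic factor. Both works rely on geodesics, which are not available for $q>0$. We know of no earlier proof of (\ref{pred}), even for $q=0$.

In this paper we prove both predictions for every $0\le q<1$, without logarithmic losses. Theorem \ref{th:main} bounds the distance from equilibrium for each initial configuration in an explicit class. Theorem \ref{th:sharp} shows that the bound has the right order in both $\ell$ and $t$. Theorem \ref{th:var} is (\ref{pred}).

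Our $q$-boson notation and the viewpoint of defects follow the work of Kuniba and Mangazeev \cite{KM} on the $U_q(A^{(1)}_2)$ zero range process. They fix finitely many particles as \emph{defects} and treat the rest in the grand canonical ensemble. The trace of $q$-boson operators then reduces to a vacuum expectation value. The neighborhood of the defects is generated by a Markov chain in the Fock index, and a telescoping sum rule counts the displaced particles.

The known stationary state of the ASEP with two classes has a similar structure, with a second class particle as the defect. Its operator ties the Fock index to the vicinity of the vacuum. An analogous sum rule then shows that, with positive probability, the defect has $\sqrt\ell$ companions within distance $\ell$. Thus second class particles of density $\delta$ occupy only a fraction $O(\delta\sqrt\ell)$ of the windows of length $\ell$.

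To bring in the dynamics, we trap the process between two stationary ones whose densities differ by $\delta\approx t^{-1/3}$. Trapping of this kind is familiar in last passage percolation \cite{CP,BBS,BF}. Here it may fail with a probability that does not tend to zero, and this is far larger than the bound we want. We overcome the difficulty by trapping all translates of the initial data on one common event, at every dyadic scale, and then averaging over the translates.

Section \ref{sec2} recalls the ASEP and the fluctuation bound that we take from the literature. Section \ref{sec3} treats the stationary states with two classes. The problem is formulated in Section \ref{sec4}, and the results are stated with examples in Section \ref{sec5}. They are derived in Section \ref{sec6} and discussed in Section \ref{sec7}. Two auxiliary lemmas are proved in Appendix \ref{app}.

We fix $0\le q<1$ and write $\gamma=1-q$ and $(z)_m=\prod_{j=0}^{m-1}(1-zq^j)$. Intervals of sites are understood as subsets of $\Z$. The $L^r$ norm is $\|\cdot\|_r$. The letter $\K$ denotes a compact interval in $(0,1)$. Positive constants $c,C$ may change from line to line. They may depend on $q$, $\K$ and the parameters declared fixed, but never on $t$, $\ell$, $R$ or the initial configuration.

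\section{Asymmetric simple exclusion process}\label{sec2}

\subsection{Basic coupling and height function}

Every bond $(x,x+1)$ carries Poisson processes of right arrows, at rate $1$, and of left arrows, at rate $q$. A right arrow turns the occupations $(1,0)$ into $(0,1)$, and a left arrow does the reverse. We write $\eta_t$ for the process started from $\eta\in\{0,1\}^\Z$. All processes use the same arrows, and random initial data are independent of the arrows.

A \emph{height function} of $\eta$ is a map $h:\Z\to\R$ with $h(x-1)-h(x)=\eta(x)$. A right arrow on $(x,x+1)$ replaces $h(x)$ by $\min(h(x-1),h(x+1)+1)$. A left arrow replaces it by $\max(h(x-1)-1,h(x+1))$. These rules commute with adding constants, and
\begin{align}\label{mono}
\eta\le\zeta\ \Rightarrow\ \eta_t\le\zeta_t,\qquad\qquad h\le g\ \Rightarrow\ h_t\le g_t.
\end{align}

Let $I=[a,b]$ be an interval with integer or infinite endpoints. Denote by $h^I$ the largest height function that agrees with $h$ on $I$. Its configuration $\eta^I$ equals $1$ for $x\le a$, equals $\eta$ for $a<x\le b$, and equals $0$ for $x>b$. The symbol $h^I_t$ stands for $(h^I)_t$. For any other height function $g$,
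\begin{align}\label{comp}
h^I\ge g+\inf_I(h-g),\qquad\qquad h\le g^I+\sup_I(h-g).
\end{align}
For $u\in\R$, the \emph{step} $\sigma^u$ is the configuration occupied exactly at $x\le u$.

\subsection{Fluctuations in equilibrium}

Let $t\ge1$. For $\lambda\in[0,1]$ put
\begin{align*}
x_\lambda=\gamma t(2\lambda-1),\qquad \bar h_\lambda(y)=\gamma t\lambda(1-\lambda)-\lambda y.
\end{align*}
The characteristic of density $\lambda$ that starts from $x_\lambda$ reaches the origin at time $t$. If $d=x_\lambda-x_\rho=2\gamma t(\lambda-\rho)$, a direct expansion gives
\begin{align}\label{tilt}
\lambda x+\bar h_\lambda(y)=\rho x+\bar h_\rho(y)+\frac{d^2}{4\gamma t}+\frac{d\,(x-x_\lambda-y)}{2\gamma t}.
\end{align}

Take two configurations that differ only at the origin and are distributed as $\nu_\lambda$ elsewhere. Let $Q_t$ be the site where they differ at time $t$. It jumps at rate at most $2$, so $\E|Q_t|\le2t$. Let $H$ be the height function of a sample of $\nu_\lambda$, normalized by $H(a)=-\lambda a$ at some site $a$. Then $\E H(x)=-\lambda x$, and \cite{FF,BS07}
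\begin{align}\label{varid}
\E H_t(y)=\bar h_\lambda(y),\qquad \Var H_t(y)=\lambda(1-\lambda)\,\E|Q_t-y+a|.
\end{align}
The only deep input we need is the bound of \cite{BS10,BS09}:
\begin{align}\label{BS}
\E|Q_t+x_\lambda|\le Ct^{2/3}\qquad(t\ge1,\ \lambda\in\K).
\end{align}
Tail estimates that imply (\ref{BS}), stated uniformly in the density, are proved in \cite{LS}.

\section{Stationary states with two classes}\label{sec3}

\subsection{Matrix product formula}

An ordered pair $\zeta^-\le\zeta^+$ is encoded by a sequence $\tau\in\{0,1,2\}^\Z$. We put $\tau_x=1$ where both are occupied, $\tau_x=0$ where both are empty, and $\tau_x=2$ where they differ. The last sites are the \emph{second class particles}. The pairs $10$, $12$, $20$ are exchanged at rate $1$, and their reversals at rate $q$.

The $q$-boson operators act on the Fock space with basis $|m\rangle$, $m\ge0$, by
\begin{align*}
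\bb|m\rangle=|m+1\rangle,\qquad\bc|m\rangle=(1-q^m)|m-1\rangle,\qquad\bk|m\rangle=q^m|m\rangle.
\end{align*}
They obey $\bc\bb-q\bb\bc=\gamma$, $\bc\bk=q\bk\bc$ and $\bk\bb=q\bb\bk$. For $0<\alpha<\beta<1$ write $\bar\alpha=1-\alpha$ and $\bar\beta=1-\beta$. Define
\begin{align*}
X_1=\alpha\beta+\bar\alpha\beta\,\bc,\qquad X_2=\bar\alpha\beta\,\bk,\qquad X_0=\bar\alpha\bar\beta+\alpha\bar\beta\,\bb .
\end{align*}
The sum $X_0+X_1+X_2$ is the transition matrix of a birth and death chain. Its reversible probability vector is
\begin{align*}
|\pi\rangle=\sum_{m\ge0}\pi(m)|m\rangle,\qquad\pi(m)=(z)_\infty\frac{z^m}{(q)_m},\qquad z=\frac{\alpha\bar\beta}{\bar\alpha\beta}<1 .
\end{align*}
Let $\langle\mathbf 1|$ be the sum of coordinates. A translation invariant measure is defined by
\begin{align}\label{mpf}
\mu_{\alpha,\beta}(\tau_1,\ldots,\tau_n)=\langle\mathbf 1|X_{\tau_1}\cdots X_{\tau_n}|\pi\rangle .
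\end{align}
This is the grand canonical matrix product state of \cite{DJLS,DLS}. Its reading as a queue is due to \cite{FM,Ma}. We include the short verification.

\begin{proposition}\label{pr:stat}
The measure $\mu_{\alpha,\beta}$ is stationary. Under it, $\zeta^-$ has law $\nu_\alpha$ and $\zeta^+$ has law $\nu_\beta$.
\end{proposition}

\begin{proof}
We have $\langle\mathbf 1|(X_1+X_2)=\beta\langle\mathbf 1|$. Since $\bc|\pi\rangle=z|\pi\rangle$, we also have $X_1|\pi\rangle=\alpha|\pi\rangle$. These identities give the marginals.

Put $e_1=\gamma\alpha\beta$, $e_2=0$ and $e_0=-\gamma\bar\alpha\bar\beta$. The $q$-boson relations yield
\begin{align*}
X_iX_j-qX_jX_i=e_iX_j-e_jX_i\qquad\text{for }ij=10,\,12,\,20 .
\end{align*}
Consequently, for all $i,j$, the net flow into the pair $ij$ through its bond is obtained by replacing $X_iX_j$ with $e_jX_i-e_iX_j$. Sum this over the bonds $(0,1),\ldots,(n,n+1)$ and over $\tau_0,\tau_{n+1}$. The sum telescopes to the difference of two terms, each equal to $(e_0+e_1)\mu_{\alpha,\beta}(\tau_1,\ldots,\tau_n)$. So the generator annihilates every cylinder probability, which implies stationarity \cite{L85}.
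\end{proof}

\subsection{The state seen from a defect}

Formula (\ref{mpf}) generates $\tau$ from right to left by a Markov chain $m_n$ in the Fock index. At step $n$ draw independent Bernoulli variables $A_n$ and $B_n$ with means $\alpha$ and $\beta$.
\begin{itemize}
\item If $A_n=B_n$, output their common value and keep the index.
\item If $(A_n,B_n)=(1,0)$, output $0$ and raise the index by one.
\item If $(A_n,B_n)=(0,1)$ and the index is $m$, then with probability $q^m$ output $2$ and keep the index. Otherwise output $1$ and lower the index by one.
\end{itemize}
We call an output $2$ a \emph{defect}. Let $N_n$ count the defects in the first $n$ steps, and put $S_n=\sum_{i\le n}(A_i-B_i)$. The rules imply the sum rule
\begin{align}\label{sumrule}
N_{n'}-N_n=(m_{n'}-m_n)-(S_{n'}-S_n).
\end{align}
Defects occur only near the vacuum, and the index cannot go below zero. So a descent of $S$ after a defect must produce further defects.

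\begin{proposition}\label{pr:cluster}
Let $\alpha<\beta$ lie in $\K$ and put $\delta=\beta-\alpha$. Divide $[1,L]$ into $r$ blocks of length $\ell$, where $L=r\ell\ge\delta^{-2}$. Let $\M$ be the number of blocks that contain a second class particle. Under $\mu_{\alpha,\beta}$,
\begin{align*}
\|\M\|_2\le C\,\delta L/\sqrt\ell .
\end{align*}
\end{proposition}

\begin{proof}
Start the chain at site $L$ and run it for $L+\ell$ steps. Number the blocks in the order in which they are visited. The total number $N$ of defects is a difference of two binomial variables, by Proposition \ref{pr:stat}. Hence
\begin{align}\label{N3}
\|N\|_3\le2\delta L+C\sqrt L\le C\delta L .
\end{align}
As $\M\le N$, we may assume that $\ell$ exceeds any given constant. The steps of $S$ are bounded, have negative mean, and have variance bounded away from zero. The Berry--Esseen theorem therefore gives $p:=\PP(S_\ell\le-2\sqrt\ell)\ge c$.

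Call a defect \emph{deep} if the index at which it occurs exceeds $\sqrt\ell$. Let $N'$ count the deep defects. Since $\pi(m)\le(1-z)/(q)_\infty$ and $\bar\alpha\beta(1-z)=\delta$, we have $\E N'\le C\delta Lq^{\sqrt\ell}$. H\"older's inequality and (\ref{N3}) give
\begin{align}\label{deep}
\|N'\|_2\le\|N'\|_1^{1/4}\|N\|_3^{3/4}\le C\delta L/\sqrt\ell .
\end{align}

Let $I_i$ indicate that block $i$ contains a defect that is not deep, and let $n_i$ be the step of the first one. Put $\M'=\sum_{i\le r}I_i$, so that $\M\le\M'+N'$. Let $Y_i$ indicate that $I_i=1$ and $S_{n_i+\ell}-S_{n_i}\le-2\sqrt\ell$. If $Y_i=1$, then (\ref{sumrule}) forces at least $\sqrt\ell$ defects in blocks $i$ and $i+1$. Thus $\sum_iY_i\le2N/\sqrt\ell$.

The variable $\Delta_i=Y_i-pI_i$ is determined by the first $(i+1)\ell$ steps. By the strong Markov property it has mean zero given the first $(i-1)\ell$ steps. Hence $\E\Delta_i\Delta_j=0$ for $|i-j|\ge2$. Since $|\Delta_i|\le I_i$, we get $\E(\sum_i\Delta_i)^2\le3\E\M'$. Therefore
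\begin{align*}
p\|\M'\|_2\le2\|N\|_2/\sqrt\ell+(3\|\M'\|_2)^{1/2},
\end{align*}
which gives $\|\M'\|_2\le C(\delta L/\sqrt\ell+1)$. Finally $1\le\delta\sqrt L\le\delta L/\sqrt\ell$, and (\ref{deep}) completes the proof.
\end{proof}

\section{Distance from equilibrium: Formulation of the problem}\label{sec4}

Fix a density $\rho\in\K$. By translation invariance it is enough to observe the window $[1,\ell]$. For a configuration $\eta$ define
\begin{align*}
d_{\ell,t}(\eta)=\sup_A\bigl|\PP(\eta_t\in A)-\nu_\rho(A)\bigr|,
\end{align*}
where $A$ runs over the events determined by the sites $1,\ldots,\ell$.

This distance can be small only if $\eta$ sends density $\rho$ to the origin at time $t$. We express that by a condition on the heights. Fix $0<\theta<1$ and $\Theta>0$, and let $R\ge t^{2/3}$. Consider the inequalities
\begin{align}
h(x)+\rho x&\ge-\frac{R^2}t-\theta\,\frac{(x-x_\rho)^2}{4\gamma t},\label{low}\\
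h(x)+\rho x&\le\frac{R^2}t+\Theta\,\frac{(x-x_\rho)^2}t.\label{up}
\end{align}
We call $\eta$ \emph{$R$-regular} if one of its height functions satisfies (\ref{low}) for all $x$, and satisfies (\ref{up}) on at least one of the half lines $x\ge x_\rho+R$ and $x\le x_\rho-R$. The property persists when $R$ is increased.

Condition (\ref{low}) says that $x_\rho$ is a nondegenerate minimizer in the Hopf--Lax formula, up to an error $R^2/t$. In particular it keeps shocks away from the origin. At the smallest scale $R=t^{2/3}$ this error is $t^{1/3}$. Independent occupations fit within it, as the next lemma shows. It is proved in Appendix \ref{app}.

\begin{lemma}\label{le:rand}
Let the $\eta(x)$ be independent, and let $h(\lfloor x_\rho\rfloor)$ be nonrandom. For fixed $\epsilon>0$ and all $R\ge t^{2/3}$, with probability at least $1-Ce^{-cR^3/t^2}$,
\begin{align*}
|h(x)-\E h(x)|\le\frac{R^2+\epsilon(x-x_\rho)^2}t\qquad\text{for all }x .
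\end{align*}
\end{lemma}

Let $R(\eta)$ be the least number of the form $2^jt^{2/3}$, $j\ge0$, for which $\eta$ is regular. The lemma implies that for each fixed $r\ge1$,
\begin{align}\label{Rmom}
\|R(\eta)\|_{L^r(\nu_\rho)}\le Ct^{2/3}.
\end{align}

To cover rarefaction fans we need one more notion. We call $\eta'$ \emph{steeper} than $\eta$ if $\eta'(x)\ge\eta(x)$ for $x\le x_\rho$ and $\eta'(x)\le\eta(x)$ for $x>x_\rho$.

\section{Distance from equilibrium: Results}\label{sec5}

\subsection{Main results}

The first theorem applies to an individual initial configuration.

\begin{theorem}\label{th:main}
Let $\rho\in\K$, $t\ge1$, $\ell\ge1$ and $R\ge t^{2/3}$. If $\eta$ is $R$-regular, then
\begin{align}
\PP\bigl(\eta_t(x)\ne\sigma^{x_\rho}_t(x)\text{ for some }x\in[1,\ell]\bigr)&\le C\sqrt\ell\,R/t,\label{coup}\\
d_{\ell,t}(\eta)&\le C\sqrt\ell\,R/t.\label{tv}
\end{align}
If in addition (\ref{up}) holds on both half lines, the same bounds are valid for every configuration steeper than $\eta$.
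\end{theorem}

We prove this in Section \ref{ss:main}. For $R$ of order $t^{2/3}$ the bound is $C\sqrt\ell\,t^{-1/3}$. The next theorem shows that it cannot be improved.

\begin{theorem}\label{th:sharp}
Fix $r\ge1$. For all $\rho\in\K$, $t\ge1$ and $\ell\ge1$,
\begin{align*}
c\min(1,\sqrt\ell\,t^{-1/3})\le\|d_{\ell,t}\|_{L^r(\nu_\rho)}\le C\min(1,\sqrt\ell\,t^{-1/3}).
\end{align*}
If $\eta$ and $\zeta$ are independent samples of $\nu_\rho$, the probability that $\eta_t$ and $\zeta_t$ differ somewhere in $[1,\ell]$ obeys the same two bounds.
\end{theorem}

Thus a window of $\ell$ sites relaxes in a time of order $\ell^{3/2}$. The case $\ell=1$ says that discrepancies between two independent equilibrium states have density of order $t^{-1/3}$ under the basic coupling.

For a local function $f$ put $P_tf(\eta)=\E f(\eta_t)$ and $\bar f(\lambda)=\int f\,d\nu_\lambda$.

\begin{theorem}\label{th:var}
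Let $f$ depend on $\ell$ consecutive sites. For $\rho\in\K$ and $t\ge1$,
\begin{align*}
\Var_{\nu_\rho}(P_tf)\le C\,\ell\,\|f\|_\infty^2\,t^{-2/3}.
\end{align*}
If $\bar f'(\rho)\ne0$, there is $c_{f,\rho}>0$ such that $\Var_{\nu_\rho}(P_tf)\ge c_{f,\rho}\,t^{-2/3}$ for all $t\ge1$.
\end{theorem}

Theorems \ref{th:sharp} and \ref{th:var} are proved in Section \ref{ss:sharp}.

\subsection{Examples}

\begin{example}
Suppose that $h(x)+\rho x$ is bounded, as for a periodic configuration of density $\rho$. Then $\eta$ is $t^{2/3}$-regular for large $t$, and $d_{\ell,t}(\eta)=O(\sqrt\ell\,t^{-1/3})$.
\end{example}

\begin{example}
Let $\eta'$ be a product state with density $\lambda_-$ on $x\le x_\rho$ and $\lambda_+$ on $x>x_\rho$, where $\lambda_-\ge\rho\ge\lambda_+$. It can be coupled to a sample of $\nu_\rho$ so as to be steeper. Theorem \ref{th:main} and Lemma \ref{le:rand} give $\E d_{\ell,t}(\eta')\le C\sqrt\ell\,t^{-1/3}$. After a translation, this is a rate of convergence along every ray of a rarefaction fan on which the density is not $0$ or $1$. The step is the case $\lambda_-=1$, $\lambda_+=0$.
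\end{example}

\begin{example}
Let $u_0:\R\to[0,1]$ be a macroscopic profile. Let the $\eta(x)$ be independent, with means $t\int_{(x-1)/t}^{x/t}u_0$. The Hopf--Lax functional at the origin is
\begin{align*}
\Phi(\xi)=-\int_0^\xi u_0+\frac{(\gamma+\xi)^2}{4\gamma}.
\end{align*}
Assume that $\Phi(\xi)\ge\Phi(\xi_*)+c(\xi-\xi_*)^2$ for all $\xi$, where $|\xi_*|<\gamma$, and that $u_0$ is Lipschitz near $\xi_*$. Then $\rho=u_0(\xi_*)$ satisfies $x_\rho=t\xi_*$. The mean height, suitably normalized, obeys (\ref{low}) and (\ref{up}) for some $\theta,\Theta$, even without the terms $R^2/t$. After enlarging $\theta$ and $\Theta$, Lemma \ref{le:rand} gives $\E R(\eta)\le Ct^{2/3}$. Hence local equilibrium holds with error $O(\sqrt\ell\,t^{-1/3})$.
\end{example}

\section{Derivation of main results}\label{sec6}

\subsection{Preliminary}

Our aim here is to show that a regular configuration evolves between two steps. The basic tool says that cutting a height function in two leaves it close to one of the halves. It is a variant of the blocking measure argument for labels of second class particles in \cite{BS10,BS09}, and is proved in Appendix \ref{app}.

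\begin{lemma}\label{le:cut}
For every height function $h$, all $a,y\in\Z$ and all $K>0$,
\begin{align*}
\PP\Bigl[\bigl(h^{(-\infty,a]}_t(y)-h_t(y)\bigr)\bigl(h^{[a,\infty)}_t(y)-h_t(y)\bigr)\ge K\Bigr]\le Cq^{K/2}.
\end{align*}
\end{lemma}

Both factors are nonnegative integers. In the next three statements we assume
\begin{align}\label{range}
\rho\in\K,\qquad t^{2/3}\le R\le\varepsilon t,
\end{align}
where $\varepsilon>0$ is sufficiently small in terms of the fixed parameters. A \emph{good event} is an event of probability at least $1-Ct^2/R^3$, determined by the arrows and by auxiliary independent configurations. It is essential that \emph{a good event does not depend on the initial data $h$ under study}.

\begin{lemma}\label{le:loc}
For each fixed $B\ge1$ there is $M=M(B)$ with the following property. Put $I=[x_\rho-MR,x_\rho+MR]$ and let $y\in[0,R]$. There is a good event $E$ such that every $h$ satisfying (\ref{low}) obeys
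\begin{align*}
\PP\bigl(E,\ h_t(y)\le\bar h_\rho(y)+BR^2/t,\ h^I_t(y)\ne h_t(y)\bigr)\le C/t .
\end{align*}
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ with $1-\theta(1+\epsilon)^2-4\epsilon\ge(1-\theta)/2$, and put $\kappa=(1-\theta)/(32\gamma)$. Take $M$ with $M-1\ge2/\epsilon$ and $\kappa(M-1)^2\ge B+1$. For small $\varepsilon$ the interval $I$ lies inside $(1-\gamma t,\gamma t-1)$.

We first divide the complement of $I$ into pieces. Starting from $b_0=\max I$, define
\begin{align*}
b_{i+1}=\min\bigl(b_i+\lfloor\epsilon(b_i-x_\rho)\rfloor,\ \lfloor\gamma t\rfloor\bigr)
\end{align*}
until $b_n=\lfloor\gamma t\rfloor$. The right pieces are the intervals $[b_i,b_{i+1}]$ and $[b_n,\infty)$. The left pieces are defined symmetrically. There are at most $C\log t$ pieces.

To each piece $W$ we attach a density $\lambda$ and a stationary height function $H$ of that density. If $W$ is bounded, let $x_\lambda$ be its endpoint nearer to $x_\rho$, and normalize $H(x_\lambda)=-\lambda x_\lambda$. For the right and left unbounded pieces take $\lambda=1$ and $\lambda=0$, with $H(x)=-\lambda x$. Put $d=x_\lambda-x_\rho$. Then $|d|\ge(M-1)R$, and the sum of $|d|^{-3}$ over all pieces is at most $CR^{-3}$.

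Let $E$ be the event that, for all pieces,
\begin{align}\label{Edef}
\sup_{x\in W}|H(x)+\lambda x|\le\kappa d^2/t,\qquad|H_t(y)-\bar h_\lambda(y)|\le\kappa d^2/t.
\end{align}
For the unbounded pieces both left sides vanish. For a bounded piece we claim that $\Var H_t(y)\le C|d|$. If $\lambda$ lies in a fixed compact neighborhood of $\K$, this follows from (\ref{varid}) and (\ref{BS}). Otherwise $|d|\ge ct$, and it follows from (\ref{varid}) and $\E|Q_t|\le2t$. By the inequalities of Kolmogorov and Chebyshev, (\ref{Edef}) fails with probability at most $Ct^2/|d|^3$. So $E$ is good.

By (\ref{mono}) and (\ref{comp}) we have $h^W_t(y)\ge\inf_W(h-H)+H_t(y)$. The infimum is attained at a site $x$ with $|x-x_\lambda|\le\epsilon|d|$. For an unbounded piece this site is the finite endpoint, since $h-H$ is monotone. Also $y\le\epsilon|d|$. On $E$ we apply (\ref{tilt}) and (\ref{low}) to obtain
\begin{align*}
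h^W_t(y)&\ge h(x)+\lambda x+\bar h_\lambda(y)-2\kappa d^2/t\\
&\ge\bar h_\rho(y)+\frac{d^2}{4\gamma t}\bigl(1-\theta(1+\epsilon)^2-4\epsilon\bigr)-\frac{R^2}t-\frac{2\kappa d^2}t\\
&\ge\bar h_\rho(y)+\kappa d^2/t\ \ge\ \bar h_\rho(y)+(B+1)R^2/t .
\end{align*}
If moreover $h_t(y)\le\bar h_\rho(y)+BR^2/t$, then every piece satisfies
\begin{align}\label{margin}
h^W_t(y)-h_t(y)\ge R^2/t\ge t^{1/3}.
\end{align}

Now remove the pieces from the outside inwards. Put $b_{n+1}=\infty$. Cutting $h^{(-\infty,b_{i+1}]}$ at $b_i$ produces $h^{(-\infty,b_i]}$ and $h^W$ with $W=[b_i,b_{i+1}]$. Suppose that the first of these three functions has the value $h_t(y)$ at $(y,t)$. By (\ref{margin}) the second has the same value, unless the event of Lemma \ref{le:cut} occurs with $K=t^{1/3}$. Descending from $i=n$ to $i=0$, we reach $h^{(-\infty,b_0]}$. Removing the left pieces from it in the same way, we reach $h^I$. The exceptional events have total probability at most $Cq^{t^{1/3}/2}\log t\le C/t$.
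\end{proof}

The next lemma supplies the upper bound on $h_t(y)$ required above.

\begin{lemma}\label{le:upper}
Let $I=[x_\rho-M_0R,x_\rho+M_0R]$ with $M_0=M(1)$, and let $y\in[0,R]$. On a good event, every height function $h$ satisfies
\begin{align*}
h_t(y)\le\max_{x\in I}\bigl(h(x)+\rho x\bigr)+\bar h_\rho(y)+CR^2/t .
\end{align*}
\end{lemma}

\begin{proof}
Take a new independent stationary height function $H$ of density $\rho$, normalized at $a=\lfloor x_\rho\rfloor$. By Lemma \ref{le:rand} it satisfies (\ref{low}) on a good event. By (\ref{varid}) and (\ref{BS}) we have $\Var H_t(y)\le CR$, so $H_t(y)\le\bar h_\rho(y)+R^2/t$ on a good event. Apply Lemma \ref{le:loc} conditionally on $H$. Since $1/t\le t^2/R^3$, there is a good event on which these two properties hold and $H^I_t(y)=H_t(y)$.

On this event $-H(x)\le\rho x+CR^2/t$ for $x\in I$. By (\ref{mono}) and (\ref{comp}) we have $h_t(y)\le H^I_t(y)+\max_I(h-H)$, and the claim follows.
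\end{proof}

\begin{proposition}\label{pr:conf}
There are a constant $M\ge1$ and a good event $G$ with the following property. For every $R$-regular $\eta$, outside an event of probability at most $C/t$, the occurrence of $G$ implies
\begin{align}\label{conf}
\sigma_t^{x_\rho-MR}\le\eta_t\le\sigma_t^{x_\rho+MR}\qquad\text{on }[1,R].
\end{align}
\end{proposition}

\begin{proof}
Let $y\in\{0,\lfloor R\rfloor\}$. Apply Lemma \ref{le:upper} at the two densities $\lambda$ with $x_\lambda=x_\rho\pm(M_0+1)R$. For small $\varepsilon$ they lie in a fixed compact neighborhood of $\K$. For one of them, the interval in that lemma is contained in the half line where (\ref{up}) holds. Together with (\ref{tilt}), this gives a constant $B$ and a good event on which
\begin{align*}
h_t(y)\le\bar h_\rho(y)+BR^2/t
\end{align*}
for all regular data. Let $G$ be the intersection, over both values of $y$, of these events and the events of Lemma \ref{le:loc}. Put $M=M(B)$, and let $a,b$ be the integer endpoints of the interval $I$ in Lemma \ref{le:loc}. On $G$, outside an event of probability at most $C/t$, we have $h^{[a,b]}_t(y)=h_t(y)$ for both values of $y$.

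Both $h^{(-\infty,b]}$ and $h^{[a,\infty)}$ lie between $h$ and $h^{[a,b]}$, so they share these equalities. The difference $h_t^{(-\infty,b]}-h_t$ is nonnegative. It is nondecreasing in $x$ because $\eta^{(-\infty,b]}\le\eta$. As it vanishes at $\lfloor R\rfloor$, it vanishes on $(-\infty,R]$. There we conclude
\begin{align*}
\eta_t=\eta_t^{(-\infty,b]}\le\sigma^b_t .
\end{align*}
In the same way the equality at $y=0$ gives $\eta_t=\eta_t^{[a,\infty)}\ge\sigma_t^a$ on $[1,\infty)$. This proves (\ref{conf}).
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:main}

We begin with (\ref{coup}). Denote its left side by $D$. The bound is trivial unless $\ell\le t^{2/3}$ and $R/t$ is less than a small constant, so we assume both. Put $r=\lceil t^{2/3}/\ell\rceil$ and $L=r\ell$. Then $t^{2/3}\le L\le2t^{2/3}$.

For $s=0,\ell,\ldots,(r-1)\ell$ let $\eta^{(s)}(x)=\eta(x-s)$. By translation invariance,
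\begin{align}\label{shift}
D=\PP\bigl(\eta^{(s)}_t\text{ and }\sigma_t^{x_\rho+s}\text{ differ somewhere in }[s+1,s+\ell]\bigr).
\end{align}
We have $s\le R$ and $(x-s-x_\rho)^2\le\theta^{-1/2}(x-x_\rho)^2+Cs^2$. Hence all $\eta^{(s)}$ are $R_0$-regular, where $R_0=CR\ge L$, for the parameters $\sqrt\theta$ and $\Theta/\sqrt\theta$. We use Proposition \ref{pr:conf} with these parameters and with a compact neighborhood $\K'$ of $\K$. Let $M$ be the resulting constant.

Introduce the scales
\begin{align*}
R_j=2^jR_0,\qquad\delta_j=\frac{MR_j}{\gamma t}\qquad(0\le j\le n).
\end{align*}
Here $n$ is the largest index with $R_n\le\varepsilon't$. The constant $\varepsilon'$ is so small that (\ref{range}) holds and $\rho\pm\delta_j\in\K'$. Note that $x_{\rho\pm\delta_j}=x_\rho\pm2MR_j$.

For each $j$ take an independent pair $\zeta^{j,-}\le\zeta^{j,+}$ with law $\mu_{\rho-\delta_j,\rho+\delta_j}$. By Lemma \ref{le:rand}, each member is $R_j$-regular for its own density with probability at least $1-Ct^2/R_j^3$. Apply Proposition \ref{pr:conf} to them, conditionally on their initial values. With probability at least $1-Ct^2/R_j^3$ we get
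\begin{align}\label{outer}
\zeta^{j,-}_t\le\sigma_t^{x_\rho-MR_j},\qquad\sigma_t^{x_\rho+MR_j}\le\zeta^{j,+}_t\qquad\text{on }[1,L].
\end{align}
Let $G_j$ be the intersection of (\ref{outer}) with the good event of Proposition \ref{pr:conf} for density $\rho$ and scale $R_j$. This event does not depend on $s$. It satisfies
\begin{align*}
\PP(G_j^c)\le Ct^2/R_j^3\le C8^{-j},\qquad\PP(G_n^c)\le C/t .
\end{align*}

Fix $s$ and $j$. On $G_j$, outside an event of probability at most $C/t$, both $\eta^{(s)}_t$ and $\sigma_t^{x_\rho+s}$ lie between $\zeta_t^{j,-}$ and $\zeta_t^{j,+}$ on $[1,L]$. They can then differ in $[s+1,s+\ell]$ only if that block contains a second class particle of the $j$th pair.

Let $\M_j$ be the number of blocks that contain such a particle at time $t$. Let $F_j$ be the event that $j$ is the first index for which $G_j$ occurs. Then $\PP(F_j)\le C8^{-j}$. Decompose (\ref{shift}) according to the $F_j$ and average over the $r$ values of $s$. This gives
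\begin{align*}
D\le\frac1r\sum_{j=0}^n\E\bigl[\M_j\mathbf 1_{F_j}\bigr]+\frac{C(n+2)}t .
\end{align*}
Each pair is stationary by Proposition \ref{pr:stat}, and $2\delta_j\ge t^{-1/3}\ge L^{-1/2}$. Proposition \ref{pr:cluster} therefore gives $\|\M_j\|_2\le Cr\delta_j\sqrt\ell$. By the Cauchy--Schwarz inequality,
\begin{align*}
D\le C\,\frac{\sqrt\ell\,R}t\sum_{j\ge0}2^j8^{-j/2}+\frac{C\log t}t\le C\,\frac{\sqrt\ell\,R}t .
\end{align*}
This is (\ref{coup}).

Next let $\zeta$ be an independent sample of $\nu_\rho$. By (\ref{coup}) and (\ref{Rmom}), the processes $\zeta_t$ and $\sigma_t^{x_\rho}$ differ in $[1,\ell]$ with probability at most $C\sqrt\ell\,t^{-1/3}$. Combining this with (\ref{coup}) for $\eta$, we obtain
\begin{align}\label{pair}
\PP\bigl(\eta_t\text{ and }\zeta_t\text{ differ somewhere in }[1,\ell]\bigr)\le C\sqrt\ell\,R/t .
\end{align}
Since $\zeta_t$ has law $\nu_\rho$, this proves (\ref{tv}).

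Finally let $\eta'$ be steeper than $\eta$, and put $a=\lfloor x_\rho\rfloor$. Then $\eta^{(-\infty,a]}\le\eta'\le\eta^{[a,\infty)}$. If (\ref{up}) holds on both half lines, the two outer configurations are $R$-regular. Whenever both agree with $\sigma_t^{x_\rho}$ on $[1,\ell]$ at time $t$, so does $\eta'_t$, by (\ref{mono}). Hence (\ref{coup}) holds for $\eta'$, and (\ref{tv}) follows as before. \qed

\subsection{Proof of Theorems \ref{th:sharp} and \ref{th:var}}\label{ss:sharp}

The upper bounds in Theorem \ref{th:sharp} follow from (\ref{tv}), (\ref{pair}) and (\ref{Rmom}). If $f$ depends on the sites $1,\ldots,\ell$, then
\begin{align}\label{fd}
|P_tf(\eta)-\bar f(\rho)|\le2\|f\|_\infty\,d_{\ell,t}(\eta).
\end{align}
This gives the upper bound in Theorem \ref{th:var}.

For the lower bounds we project $P_tf$ on linear functions. Let $\nabla_xg$ be the change of $g$ when $\eta(x)$ is switched from $0$ to $1$. Put $\Lambda=\max_x\|\nabla_xf\|_\infty$ and $a_x=\int\nabla_xP_tf\,d\nu_\rho$. The sum $\sum_x\|\nabla_xP_tf\|_\infty$ is finite \cite{L85}. We may therefore differentiate $\int P_tf\,d\nu_\lambda=\bar f(\lambda)$ in $\lambda$, and find $\sum_xa_x=\bar f'(\rho)$. The basic coupling gives
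\begin{align*}
|a_x|\le\Lambda\,\PP(x+Q_t\in[1,\ell]).
\end{align*}
Let $I=[x_\rho+1-w,\,x_\rho+\ell+w]$. By (\ref{BS}),
\begin{align*}
\sum_{x\notin I}|a_x|\le\Lambda\ell\,\PP(|Q_t+x_\rho|>w)\le C\Lambda\ell\,t^{2/3}/w .
\end{align*}
Assume $\bar f'(\rho)\ne0$, and choose $w$ so that the right side equals $|\bar f'(\rho)|/2$. The variables $\eta(x)-\rho$ are orthogonal, and the covariance of $\eta(x)$ with $P_tf$ is $\rho(1-\rho)a_x$. Hence
\begin{align}\label{lower}
\Var_{\nu_\rho}(P_tf)\ge\frac{\rho(1-\rho)}{|I|}\Bigl(\sum_{x\in I}a_x\Bigr)^2\ge\frac{c\,\bar f'(\rho)^2}{\ell+t^{2/3}\Lambda\ell/|\bar f'(\rho)|}.
\end{align}
This finishes the proof of Theorem \ref{th:var}.

Now let $\ell\le t^{2/3}$ and take
\begin{align*}
f=\tanh\Bigl(\ell^{-1/2}\sum_{x=1}^\ell(\eta(x)-\rho)\Bigr).
\end{align*}
Then $\Lambda\le\ell^{-1/2}$. By Chebyshev's inequality the argument of $\tanh$ is bounded by a constant with probability at least $1/2$, so $\bar f'(\rho)\ge c\sqrt\ell$. From (\ref{fd}) and (\ref{lower}) we get $\|d_{\ell,t}\|_2\ge c\sqrt\ell\,t^{-1/3}$. H\"older's inequality and the upper bound for $r=4$ give
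\begin{align*}
\|d_{\ell,t}\|_1\ge\|d_{\ell,t}\|_2^3\,\|d_{\ell,t}\|_4^{-2}\ge c\sqrt\ell\,t^{-1/3}.
\end{align*}
The case $\ell>t^{2/3}$ follows because $d_{\ell,t}$ is nondecreasing in $\ell$. Lastly, given $\eta$, the probability in (\ref{pair}) is at least $d_{\ell,t}(\eta)$. This proves the remaining lower bound. \qed

\section{Discussion}\label{sec7}

We have shown that the ASEP on $\Z$ approaches equilibrium on $\ell$ sites at the rate $\sqrt\ell\,t^{-1/3}$. The factor $t^{-1/3}$ is the uncertainty in the density carried to the origin. The factor $\sqrt\ell$ reflects the clustering of second class particles. Merely counting them would give $\ell\,t^{-1/3}$, which is useless for $\ell>t^{1/3}$. The view from a defect in Proposition \ref{pr:cluster} is what extends the estimate to the correlation length $t^{2/3}$.

Several questions are not settled here. We have not shown that $t^{2/3}\Var_{\nu_\rho}(P_tf)$ converges. When $\bar f'(\rho)=0$ we expect a faster decay, but we prove only the bound $O(t^{-2/3})$. Our constants are not uniform as $q\to1$, so the crossover to the symmetric rate is not covered. It would also be natural to seek the analogue of Theorem \ref{th:main} for the zero range process of \cite{KM}. Its stationary state has a similar $q$-boson structure, but Lemma \ref{le:cut} would need a substitute that allows multiple jumps.

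\appendix
\section{Proof of Lemmas \ref{le:rand} and \ref{le:cut}}\label{app}

\begin{proof}[Proof of Lemma \ref{le:rand}]
Let $U_0$ be the set of sites with $|x-x_\rho|\le R$. For $j\ge1$ let $U_j$ be the set with $2^{j-1}R<|x-x_\rho|\le2^jR$. On $U_j$ the permitted deviation is at least $c4^jR^2/t$. There $h(x)-\E h(x)$ is a partial sum of at most $2^jR+1$ independent centered variables bounded by $1$. By Hoeffding's maximal inequality, the bound fails somewhere on $U_j$ with probability at most $C\exp(-c8^jR^3/t^2)$. Since $R^3\ge t^2$, summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cut}]
Keep only the arrows inside a finite segment that contains $a$ and $y$ in its interior. Almost surely the heights at $(y,t)$ are unaffected once the segment is large enough. So it suffices to prove the bound for each such finite system.

Put $\eta^-=\eta^{(-\infty,a]}$ and $\eta^+=\eta^{[a,\infty)}$. Then $\eta^-_t\le\eta_t\le\eta^+_t$. Call a site of the segment \emph{marked} if $\eta_t^-$ and $\eta_t^+$ differ there. Reading $\eta_t$ at the marked sites from left to right gives a binary word $\omega_t$, with fixed numbers of $0$'s and $1$'s. Let $\mathrm{inv}(\omega)$ be the number of pairs in which a $1$ precedes a $0$. Initially $\omega_0=0\cdots01\cdots1$, so $\mathrm{inv}(\omega_0)=0$.

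The heights of $\eta^-$ and $\eta$ agree at the left end of the segment at all times. Hence the first factor in the lemma is the number of $1$'s at marked sites $x\le y$. Likewise the second factor is the number of $0$'s at marked sites $x>y$. Their product is at most $\mathrm{inv}(\omega_t)$.

Write $\xi_t=(\eta^-_t,\eta^+_t)$. The pair $(\xi_t,\omega_t)$ is a finite Markov chain with two kinds of moves. An arrow between two marked sites leaves $\xi$ unchanged. It turns adjacent letters $10$ into $01$ at rate $1$, and $01$ into $10$ at rate $q$. These moves satisfy detailed balance for the weight $q^{\mathrm{inv}(\omega)}$. Every other arrow leaves $\omega$ unchanged and acts on $\xi$ independently of $\omega$.

It follows that $q^{\mathrm{inv}(\omega)}\PP(\xi_t=\xi)$ solves the forward equation of the chain. At time $0$ it dominates the law of $(\xi_0,\omega_0)$, so it dominates the law at all times. Summing over $\xi$ gives
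\begin{align*}
\PP(\omega_t=\omega)\le q^{\mathrm{inv}(\omega)}.
\end{align*}
The words with $j$ inversions are at most as numerous as the partitions of $j$, whose number we denote by $p(j)$. Therefore
\begin{align*}
\PP(\mathrm{inv}(\omega_t)\ge K)\le\sum_{j\ge K}p(j)q^j\le q^{K/2}\prod_{i\ge1}(1-q^{i/2})^{-1}.
\end{align*}
The last product is finite and does not depend on the segment.
\end{proof}

\end{document}
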